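\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\emphdef}[1]{\textbf{\emph{#1}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Constant Factor Approximation for Cutting\\ Graphs and Surfaces into Planar Pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A planarizing set of a graph is a set of vertices whose removal leaves a planar graph. We give a deterministic polynomial time algorithm that approximates the smallest planarizing set of an arbitrary graph within an absolute constant factor. To our knowledge, the best previous polynomial time guarantee was a factor $O(\OPT^{\varepsilon})$ for each fixed $\varepsilon>0$.

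The algorithm first removes $O(\OPT)$ vertices and embeds the rest on a surface of genus $O(\OPT)$. It then cuts this surface. For the second stage, we give a polynomial time constant factor approximation of the shortest subgraph that cuts a surface into pieces of genus zero. The factor does not depend on the genus.
\end{abstract}

\section{Introduction}

Many problems are much easier on planar graphs than on general graphs. A standard way to handle a graph that is close to planar is therefore to cut it until it becomes planar, to solve the problem on the pieces, and to repair the solution along the cut. The loss is governed by the size of the cut, so one wants to find a cut that is nearly as small as possible.

When the graph is given with an embedding on a surface of genus $g$, the most studied cut is the \emph{cut graph}, a subgraph whose complement is a disk. Erickson and Har-Peled~\cite{EH} proved that finding a shortest one is NP-hard and gave an $O(\log^2 g)$ approximation. Cohen-Addad and de Mesmay~\cite{CM} obtained a $(1+\varepsilon)$ approximation in time $f(\varepsilon,g)n^3$, and asked about constant factors in polynomial time; see~\cite{CCMM} for lower bounds on exact algorithms. As a tool for making graphs planar, cut graphs have two limitations. They may be far longer than necessary: a long thin torus becomes planar after one short cut, while all its cut graphs are long. They also require an embedding, which often is not part of the input.

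The formulation free of both limitations is \emph{vertex planarization}. A \emphdef{planarizing set} of a graph $G$ is a set $X$ of vertices such that $G-X$ is planar, and we write $\OPT$ for the smallest size of such a set. Computing $\OPT$ is NP-hard~\cite{LY}, and it can be done in time $2^{O(\OPT\log\OPT)}n$~\cite{JLS}. Fomin, Lokshtanov, Misra and Saurabh~\cite{FLMS} gave constant factor approximations for vertex deletion to every minor-closed class of bounded tree-width, but their method does not cover planarity. For graphs of bounded degree, Chekuri and Sidiropoulos~\cite{CS} obtained a ratio polynomial in $\OPT$ and $\log n$, and a polylogarithmic ratio follows from work of Kawarabayashi and Sidiropoulos~\cite{KS17,KS19}. For general graphs, the latter authors~\cite{KS17} obtained a polylogarithmic ratio in time $n^{O(\log n/\log\log n)}$, and a ratio $O(n^\varepsilon)$ in time $n^{O(1/\varepsilon)}$. Jansen and W{\l}odarczyk~\cite{JW} replaced $n$ by $\OPT$ in these ratios. To our knowledge, the existence of a polynomial time constant factor approximation has remained open, even for bounded degree.

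\paragraph{Our results.} We answer this question positively.

\begin{theorem}\label{T:main}
There are an absolute constant $c$ and a deterministic polynomial time algorithm that, given any graph $G$, computes a planarizing set of $G$ of size at most $c\cdot\OPT$.
\end{theorem}

Unless P${}={}$NP, the constant cannot be brought arbitrarily close to one. Indeed, extending every edge of a graph to a copy of $K_5$ with three new vertices produces a graph for which $\OPT$ is the vertex cover number of the original graph, and the latter is hard to approximate~\cite{DS}. By removing the edges incident to the output, we also get an $O(\Delta)$ approximation for the edge deletion version in graphs of maximum degree $\Delta$. Both the constant $c$ and the exponent of the running time are large, and we do not try to optimize them.

The proof goes through a result on surfaces. A subgraph of an embedded graph is a \emphdef{planarizing subgraph} if cutting the surface along it leaves only pieces of genus zero.

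\begin{theorem}\label{T:surface}
There is a deterministic polynomial time algorithm that, given a graph with nonnegative edge lengths cellularly embedded on a closed surface of any genus, orientable or not, computes a planarizing subgraph whose length is within an absolute constant factor of the minimum.
\end{theorem}

The thin torus shows that Theorem~\ref{T:surface} cannot be obtained by returning a cut graph, even an optimal one.

\paragraph{Our techniques.} As in~\cite{KS17}, we pass through an auxiliary surface. The proof has three ingredients.

\begin{enumerate}
\item We shrink the graph by deleting edges that do not affect its genus, and group the remaining edges into planar parts with boundaries of constant size. When this process stops, either there are $O(\OPT)$ parts, which gives an embedding of genus $O(\OPT)$, or every optimal solution meets a constant fraction of the parts.
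\item In the second case, a local ratio step removes a vertex and pays for it. After $O(\OPT)$ such steps we are in the first case.
\item We cut the resulting surface in rounds. In each round, local search finds a short subgraph that removes most of the genus, and a neighborhood of this subgraph is then made free of charge. This decreases the optimum by a constant fraction of the cost of the round, so that no logarithmic factor accumulates.
\end{enumerate}

The edge deletions of the first step may change $\OPT$ drastically. This does no harm, because we use them only to find an embedding, and the final cut is computed after all the edges have been put back.

Several of the ideas have precedents. The exponential growth argument behind our edge deletions is in the spirit of the results of Mohar~\cite{Moh} and of Seymour and Thomas~\cite{ST} on embeddings of logarithmic face-width. The grouping into parts adapts the protrusion decompositions of~\cite{FLST}. Charging vertices in proportion to their degree in a reduced graph, by sampling or by the local ratio method~\cite{BE}, is familiar from~\cite{BBF,FLMS}. The last step combines the greedy cutting of short cycles from~\cite{EH} with analogues of path exchanges~\cite{IW} and moats~\cite{GW} for Steiner trees.

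\paragraph{Organization of the paper.} Section~\ref{S:prelim} collects the definitions and the known results that we use. Section~\ref{S:structure} proves a structure theorem, which is the first ingredient above. In Section~\ref{S:algorithm} we deduce Theorem~\ref{T:main} from it and from Theorem~\ref{T:surface}. The latter is proved in Section~\ref{S:surface}.

\section{Preliminaries}\label{S:prelim}

The input of Theorem~\ref{T:main} may be assumed simple. The graphs of Theorem~\ref{T:surface} may have loops and multiple edges. We identify a set of edges $K$ with the subgraph that it forms, and $|K|$ is its number of edges. Logarithms are in base two.

\paragraph{Graphs on surfaces.} We refer to Mohar and Thomassen~\cite{MT} for background. \emphdef{Genus} always means Euler genus. An embedding is described by a rotation at each vertex and a sign on each edge, and it places each component of the graph cellularly on its own closed surface. For an embedded graph $G$, we write $\gamma(G)$ for the sum of the genera of these surfaces. Thus $\gamma(G)$ depends on the embedding.

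Minors of $G$ inherit an embedding of no larger genus. In particular, $\gamma(G_1)+\gamma(G_2)\le\gamma(G)$ for vertex-disjoint subgraphs $G_1$ and $G_2$. Two vertices can be identified while increasing the genus by at most two.

A \emphdef{bridge} of a cycle $C$ is a chord of $C$, or a component of $G-V(C)$ together with its edges to $C$. Its vertices on $C$ are its \emphdef{attachments}.

\paragraph{Planar graphs.} We use three classical theorems.

\begin{theorem}[\cite{RST,GT}]\label{T:grid}
Given a planar graph and an integer $w$, one can find in polynomial time either a $w\times w$ grid minor or a tree decomposition of width $O(w)$.
\end{theorem}

\begin{theorem}[\cite{Fre}]\label{T:division}
For every sufficiently large $r$, the edges of a simple planar graph with $n$ vertices can be partitioned into $O(n/r+1)$ regions such that each region has at most $r$ vertices, of which $O(\sqrt r)$ are shared with other regions.
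\end{theorem}

\begin{theorem}[\cite{RV,Tho}]\label{T:facewidth}
If a planar graph is cellularly embedded on a connected surface other than the sphere, then some non-contractible simple closed curve meets the graph only in vertices, and in at most two of them.
\end{theorem}

\paragraph{Cutting and homology.} Let $M$ be a graph embedded on a possibly disconnected closed surface $\Sigma$, and let $K$ be a set of edges. Remove a regular neighborhood of $K$ and shrink each resulting boundary circle to a new vertex. We denote the resulting embedded graph by $M/K$. Equivalently, $M/K$ is obtained by deleting $K$ in the dual graph and dualizing back. Its edges are those of $M$ outside $K$, and a subgraph that is vertex-disjoint from $K$ is unchanged. We have
\[
(M/K)/(K'\setminus K)=M/(K\cup K')\qquad\text{and}\qquad \gamma(M/K)\le\gamma(M).
\]
The subgraph $K$ is planarizing exactly when $\gamma(M/K)=0$. We write $\opt(M)$ for the least number of edges of a planarizing subgraph.

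Homology has coefficients in $\mathbb Z_2$. The space $H_1(\Sigma)$ has dimension $\gamma(M)$, and its intersection form is nondegenerate. The \emphdef{even subgraphs} of $K$, those with all degrees even, form its cycle space. We denote the dimension of this space by $\rk K$, and its image in $H_1(\Sigma)$ by $L(K)$. An even subgraph or a closed walk is \emphdef{null} if its homology class is zero.

\begin{lemma}\label{L:homology}
Let $K\subseteq K'$ be sets of edges of $M$, and let $L=L(K)$.
\begin{enumerate}
\item[(a)] $\gamma(M/K)=\codim L-\dim(L\cap L^\perp)$. In particular, $\gamma(M/K)$ depends only on $L$.
\item[(b)] $L\cap L^\perp$ is spanned by a family of closed walks with $2|K|$ edges in total.
\item[(c)] $\gamma(M/K)\le\gamma(M/K')+2(\rk K'-\rk K)$. In particular, $\opt(M)\ge\gamma(M)/2$.
\item[(d)] If $K$ is an inclusionwise minimal planarizing subgraph, then it has no vertex of degree one, and $\rk K\le\gamma(M)$.
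\end{enumerate}
\end{lemma}

\begin{proof}
On a compact surface, the rank of the intersection form is the genus, and its radical is spanned by the boundary circles. Applied to a regular neighborhood of $K$, this gives~(b). By Lefschetz duality, the homology of the complement of this neighborhood has image $L^\perp$ in $H_1(\Sigma)$. So $\gamma(M/K)$ is the rank of the form on $L^\perp$, which is~(a).

The subspace $L(K')^\perp$ has codimension at most $\rk K'-\rk K$ in $L^\perp$, and restricting a bilinear form to a hyperplane lowers its rank by at most two. This gives~(c). For~(d), a pendant edge or an edge of a null even subgraph can be deleted without changing $L$.
\end{proof}

In a graph $K$ of minimum degree at least two, the \emphdef{nodes} are the vertices of degree at least three, together with one chosen vertex in each component that is a cycle. They divide $K$ into at most $3\rk K$ paths, possibly closed, which we call \emphdef{branches}. Every even subgraph of $K$ is a union of branches.

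\section{Structure Theorem}\label{S:structure}

The structure theorem provides an embedding together with weights on the vertices. If the genus of the embedding is much larger than $\OPT$, then a constant fraction of the weight lies on any optimal solution. We write $y(X)=\sum_{v\in X}y(v)$.

\begin{theorem}\label{T:structure}
There are an absolute constant $\delta>0$ and a polynomial time algorithm that, given a simple graph $G=(V,E)$, computes weights $y\colon V\to\{0,\dots,|V|\}$ and an embedding of $G$ of genus at most $2y(V)$, such that every planarizing set $X$ of $G$ satisfies
\[
y(X)+|X|+1\ \ge\ \delta\, y(V).
\]
\end{theorem}

\subsection{Edges that do not affect the genus}

The \emphdef{boundary} $\partial U$ of a subgraph $U$ of a graph $H$ is the set of vertices of $U$ incident to an edge of $H$ outside $U$. Suppose that $U$ is planar, and fix a drawing of it on the sphere. A \emphdef{nest} of depth $d$ in $U$ is a sequence of disjoint cycles $C_0,\dots,C_d$ in one component of $U$, bounding closed disks $D_0\subset\dots\subset D_d$, such that $D_d$ contains no vertex of $\partial U$.

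In the next two lemmas, the words ``inside'' and ``outside'' refer to this fixed drawing, whereas $\gamma$ refers to another, arbitrary, embedding. The first lemma says that the inside of a nest can be put back at a cost proportional to the genus of a thin annulus around it.

\begin{lemma}\label{L:flatten}
Let $C^-,C^0,C^+$ be a nest in a planar subgraph of $H$. Let $W$ be the subgraph drawn in the closed annulus between $C^-$ and $C^+$, and let $H'$ be obtained from $H$ by deleting everything drawn strictly inside $C^-$. Given any embedding of $H'$, one can compute in polynomial time an embedding of $H$ of genus at most $\gamma(H')+12\gamma(W)$.
\end{lemma}

\begin{proof}
Components of $H$ lying strictly inside $C^+$ are planar, and we ignore them. Put $h=\gamma(W)$.

Start with $C=C^0$. While some path disjoint from $C^+$ joins two vertices of $C$ through the outside of $C$, use it to enlarge the disk bounded by $C$. Let $A$ and $B$ be the bridges of the final cycle $C$ that contain $C^+$ and $C^-$, respectively. Every bridge outside $C$ other than $A$ has at most one attachment. By planarity, every bridge inside $C$ other than $B$ has all its attachments on one closed arc between consecutive attachments of $B$.

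\emph{The part to be redrawn.} Let $S$ initially be the set of attachments of $B$, in the cyclic order of $C$. For $s\in S$, let $I(s)$ be the open arc of $C$ that contains $s$ and lies between the two neighbors of $s$ in the current set $S$. While $|S|>3$ and some $I(s)$ contains no attachment of $A$, remove $s$ from $S$.

At the end, an open arc between consecutive vertices of $S$ that contains an attachment of $B$ contains no attachment of $A$. Let $B^+$ be the union of $B$, of these arcs, and of all the bridges attached to their interiors. Then $B^+$ meets the rest of $H$ only in $S$. It can be drawn in a disk with $S$ on the boundary in its cyclic order: we use the fixed drawing, and move to the inside the outer bridges, each of which has a single attachment.

The graph $(B\cap W)-V(C)$ is connected, since paths through the inside of $C^-$ can be rerouted along $C^-$. In the given embedding of $H'$, contract it to a vertex $\beta$. Keep one edge from $\beta$ to each vertex of $S$, call these edges \emph{spokes}, and delete the rest of $B^+$ except for the vertices of $S$. If the spokes appear around $\beta$ in the order of $S$ or in the reverse order, we can draw $B^+$ in a thin neighborhood of the spokes. This embeds $H$ without increasing the genus.

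In general, let $q$ be the number of pairs of consecutive vertices of $S$ whose spokes are not consecutive around $\beta$. If $q>0$, then the rotation at $\beta$ consists of $q$ blocks, each an interval of $S$ read in one of the two directions. We put the blocks in the correct order, reversing some of them and changing the signs of the spokes in the reversed ones. Only the faces through the $q$ corners between blocks are affected, so by Euler's formula the genus increases by at most $q$. It remains to prove that $q\le12h$.

\emph{Bounding $q$.} The contraction that defines $\beta$ can be performed in the surface $\Sigma_W$ of genus $h$ on which $W$ is embedded, and it gives the same rotation of the spokes there. If $h=0$, the spokes all lie in one of the two disks bounded by $C$, so $q=0$. If $h\ge1$ and $|S|<8$, the bound is trivial.

Assume that $|S|\ge8$, so that every $I(s)$ contains an attachment of $A$. Choose a set $S'\subseteq S$ of $p=\lfloor|S|/2\rfloor\ge4$ vertices, with one or two vertices of $S$ between any two consecutive ones. The arcs $I(s)$, for $s\in S'$, are disjoint. Still in $\Sigma_W$, contract the connected graph $(A\cap W)-V(C)$ to a vertex $\alpha$. For each $s\in S'$, contract a subpath of $I(s)$ joining $s$ to an attachment of $A$.

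We have now drawn in $\Sigma_W$ a bipyramid $J$: a cycle through $S'$, called the rim, and two vertices $\alpha,\beta$ adjacent to all of $S'$. The vertices of $S\setminus S'$ are regarded as points on the rim edges. The graph $J$ has $p+2$ vertices, $3p$ edges and exactly $2p$ triangles, two on each rim edge. By Euler's formula, at least $2p-h$ faces of this drawing are disks. Each has at least three sides, and there are $6p$ sides in total. So at least $4(2p-h)-6p=2p-4h$ faces are triangular disks. No triangle bounds two faces, because all degrees in $J$ exceed two. Hence, for all but at most $4h$ rim edges, both triangles on the edge bound disk faces.

Consider such a rim edge. A spoke ending in its interior runs in one of these two faces, necessarily in the one incident to $\beta$, and no other spoke runs in that face. As the face is a disk, the spokes to this closed rim edge are consecutive around $\beta$ and in the correct order. Each of the other rim edges accounts for at most three pairs, so $q\le12h$.
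\end{proof}

With a nest of logarithmic depth, the loss disappears.

\begin{lemma}\label{L:irrelevant}
Let $U$ be a planar subgraph of $H$ with $|\partial U|=b$. Let $C_0,\dots,C_d$ be a nest in $U$ with $d\ge100\log(b+2)$, and let $e$ be an edge of $C_0$. Given any embedding of $H-e$, one can compute in polynomial time an embedding of $H$ of no larger genus.
\end{lemma}

\begin{proof}
Let $U_i$ be the subgraph drawn in $D_i$. In the given embedding, let $g=\gamma(H-e)$ and $a_i=\gamma(U_i-e)$.

Suppose first that $a_d\ge2b$. The edges outside $U$ form a subgraph that is vertex-disjoint from $U_d$, so its genus is at most $g-2b$. We take its disjoint union with the planar drawing of $U$ and identify the $b$ pairs of boundary vertices. This embeds $H$ with genus at most $g$.

Suppose now that $a_d<2b$. Let $h_i$ be the genus of the subgraph drawn in the closed annulus between $C_{i+1}$ and $C_{i+3}$. This subgraph is disjoint from $U_i$, so $a_{i+3}\ge a_i+h_i$. If $12h_i>a_i$ held for all $i\le d-3$, we would have $a_3\ge1$ and $a_{3j}\ge(13/12)^{j-1}$ for $1\le j\le d/3$, which contradicts $a_d<2b$. So $12h_i\le a_i$ for some $i$. Deleting everything strictly inside $C_{i+1}$ leaves a graph disjoint from $U_i$, hence of genus at most $g-a_i$. Lemma~\ref{L:flatten} gives an embedding of $H$ of genus at most $g-a_i+12h_i\le g$.
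\end{proof}

We call an edge \emphdef{irrelevant} if it is given together with a nest as in Lemma~\ref{L:irrelevant}.

\subsection{Grouping the edges into parts}

Let $b_0$ be a sufficiently large absolute constant. A \emphdef{part} of $H$ is a planar subgraph $P$ with $|\partial P|\le b_0$, such that the closure of some connected component of the topological space $P\setminus\partial P$ contains all of $\partial P$. A single edge is a part.

\begin{lemma}\label{L:parts}
Given a planar subgraph $U$ of $H$, one can find in polynomial time either an irrelevant edge, or a partition of the edges of $U$ into at most $2^{b_0+1}(|\partial U|+1)^{1.8}$ parts.
\end{lemma}

\begin{proof}
Suppose that $b=|\partial U|>b_0$, and apply Theorem~\ref{T:grid} with $w=\lceil b^{2/3}\rceil$.

A $w\times w$ grid minor yields a subdivided wall of order $\Omega(w)$. This wall contains $b+1$ disjoint subwalls of order $\Omega(b^{1/6})$. A wall is a subdivision of a $3$-connected graph, so its drawing on the sphere is unique, and these subwalls occupy disjoint disks. One of the disks avoids $\partial U$. The corresponding subwall contains a nest of depth $\Omega(b^{1/6})$, which is at least $100\log(b+2)$ for $b_0$ large. We have found an irrelevant edge.

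A tree decomposition of width $O(w)$ yields a separation of $U$ of order $O(w)$ with at most $2b/3$ vertices of $\partial U$ strictly on either side. It partitions the edges of $U$ into two subgraphs, each with boundary of size at most $2b/3+O(b^{2/3})\le0.68\,b$. We recurse on both. Since $0.68^{1.8}<1/2$, unless an irrelevant edge is found we end with at most $2(b+1)^{1.8}$ subgraphs, each with at most $b_0$ boundary vertices.

For each of these subgraphs $R$, we group the components of $R\setminus\partial R$ according to the subset of $\partial R$ in their closure. This splits $R$ into at most $2^{b_0}$ parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:structure}]
Let $r$ be a constant, large in terms of $b_0$. We maintain a subgraph $H$ of $G$ and a partition of its edges into parts. Initially $H=G$ and every edge is a part. A part is \emph{active} if its boundary is nonempty.

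We look by brute force for a set $\mathcal U$ of at most $r$ active parts whose union $U$ is planar and satisfies
\begin{equation}\label{E:reduce}
|\mathcal U|>2^{b_0+1}(|\partial U|+1)^{1.8}.
\end{equation}
If there is one, we apply Lemma~\ref{L:parts} to $U$. If it returns an irrelevant edge, we delete this edge from $H$ and go back to the partition into single edges. Otherwise we replace $\mathcal U$ by the new parts. This decreases the number of active parts and does not change the boundaries of the other parts. So the process stops in polynomial time.

At the end, let $m$ be the number of active parts, and let $y(v)$ be the number of parts having $v$ on their boundary. Then $y(V)\le b_0m$. We draw each part in the plane and make at most $y(V)$ identifications of vertices, which embeds $H$ with genus at most $2y(V)$. Lemma~\ref{L:irrelevant}, applied to the deleted edges in reverse order, gives an embedding of $G$ with the same bound.

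Let $\eta=1/(4rb_0)$ and $\delta=\eta/b_0$. It suffices to show that no planarizing set $X$ satisfies $y(X)+|X|+1<\eta m$. Suppose that $X$ does, so that in particular $m>r$. Call an active part \emph{dirty} if it contains a vertex of $X$, and \emph{clean} otherwise. There are at most $y(X)+|X|<\eta m$ dirty parts.

Let $I$ be the bipartite graph joining each clean part to its boundary vertices. By the last condition in the definition of a part, $I$ is a minor of a subdivision of $G-X$, so it is planar. It has at most $(b_0+1)m$ vertices. Theorem~\ref{T:division} divides it into $O(b_0m/r)$ regions. The number of clean parts that are shared between regions is $O(b_0m/\sqrt r)\le m/4$.

Call a region \emph{spoiled} if one of its unshared vertices is a boundary vertex of a dirty part. There are at most $b_0\eta m$ spoiled regions, and they contain at most $rb_0\eta m=m/4$ parts. As there are at least $3m/4$ clean parts, at least $m/4$ of them are unshared and lie in unspoiled regions. So in some unspoiled region, the set $\mathcal U$ of unshared parts has size $\Omega(r/b_0)$. It has size at most $r$, and its union $U$ is planar since it avoids $X$.

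Let $v\in\partial U$, and let $P\notin\mathcal U$ be a part containing $v$. The vertex $v$ belongs to the region. If it is unshared, then $P$ is clean and belongs to the region, so $P$ is one of the shared parts of the region. Hence $|\partial U|=O(b_0\sqrt r)$. For fixed $b_0$, the left side of~\eqref{E:reduce} is thus $\Omega(r)$ and the right side is $O(r^{0.9})$. For $r$ large, this contradicts the fact that the process has stopped.
\end{proof}

\section{Algorithm}\label{S:algorithm}

We now prove Theorem~\ref{T:main}, assuming Theorem~\ref{T:surface}. We first use the weights of the structure theorem to reach an embedding of small genus.

\begin{proposition}\label{P:embed}
Given a graph $G$ and an integer $k\ge1$, one can compute in polynomial time a set $Y$ of vertices and an embedding of $G-Y$ of genus at most $8k/\delta$. If $\OPT\le k$, then $|Y|\le2k/\delta$.
\end{proposition}

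\begin{proof}
Start with $Y=\emptyset$, and give every vertex $v$ a budget $w(v)=1$. Apply Theorem~\ref{T:structure} to $G-Y$, and extend $y$ by zero on $Y$. If $y(V)\le4k/\delta$, stop and return the embedding. Otherwise subtract $\lambda y$ from $w$, with $\lambda\ge0$ as large as possible subject to $w\ge0$. Move to $Y$ a vertex $v$ with $y(v)>0$ and $w(v)=0$, and repeat. There are at most $|V|$ iterations, and each multiplies the common denominator of the budgets by at most $|V|$.

Let $X$ be a planarizing set of $G$ with $|X|\le k$. Then $X\setminus Y$ is a planarizing set of $G-Y$. So in every iteration that does not stop,
\[
y(X)\ge\delta y(V)-2k\ge\delta y(V)/2 .
\]
The vertices of $X$ lose a budget of at most $k$ in total. Hence all the vertices together lose at most $2k/\delta$. Each vertex of $Y$ has lost its whole budget.
\end{proof}

The embedding of Proposition~\ref{P:embed} need not resemble a planar embedding of $G-X$. The next lemma shows that this costs only a term linear in the genus. Recall that the \emphdef{radial graph} of an embedded graph has a vertex for each vertex and for each face, and an edge for each corner, joining its vertex to its face. It is cellularly embedded on the same surface, with one quadrilateral face for each original edge. We disregard isolated vertices.

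\begin{lemma}\label{L:radial}
Let $G'$ be a graph embedded with genus $g$, and let $M$ be its radial graph. If $G'$ has a planarizing set of size at most $k$, then $\opt(M)\le2k+10g$. Conversely, if $K$ is a planarizing subgraph of $M$, then the at most $|K|$ vertices of $G'$ that lie on $K$ form a planarizing set of $G'$.
\end{lemma}

\begin{proof}
The converse is immediate, since the rest of $G'$ is drawn in the complement of $K$, which has genus zero.

For the first statement, let $S$ initially be a planarizing set of size at most $k$. While the inherited embedding of $G'-S$ has a component of positive genus, we apply Theorem~\ref{T:facewidth} to this component and add the one or two vertices of the curve to $S$. What remains of the component is drawn in the surface cut along a non-contractible curve. So either its total genus has decreased, or it has at least two components of positive genus. In both cases the sum of $2\gamma(R)-1$ over the components $R$ of positive genus decreases. After at most $2g$ steps we have $\gamma(G'-S)=0$ and $|S|\le k+4g$.

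Let $K_S$ be the set of edges of $M$ incident to $S$. Remove from the surface $K_S$ and all the face vertices of $M$. What is left is homeomorphic to an open regular neighborhood of $G'-S$, together with an open disk for each edge of $G'$ with both ends in $S$. So $K_S$ is planarizing. Let $K\subseteq K_S$ be a minimal planarizing subgraph. By Lemma~\ref{L:homology}(d), it has at most $|K|/2$ face vertices, and $|K|\le|V(K)|+g\le|S|+|K|/2+g$. Hence $|K|\le2k+10g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $G$ is planar, we return the empty set. Otherwise we run the following steps for each $k=1,\dots,|V|$, and keep the smallest set found.
\begin{enumerate}
\item Compute $Y$ and an embedding of $G-Y$ with Proposition~\ref{P:embed}.
\item Apply Theorem~\ref{T:surface} to the radial graph $M$ of each component, with unit lengths. Let $K$ be the union of the outputs.
\item Take $Y$ together with the vertices of $G-Y$ that lie on $K$.
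\end{enumerate}
By Lemma~\ref{L:radial}, the result is always a planarizing set. For $k=\OPT$ we have $|Y|\le2k/\delta$, and the same lemma gives $|K|=O(k+k/\delta)$. The result then has size $O(\OPT)$.
\end{proof}

\section{Computing short planarizing subgraphs on surfaces}\label{S:surface}

It remains to prove Theorem~\ref{T:surface}. Until the end of its proof, all edges have length one. Surfaces may be disconnected.

\subsection{Cutting at one scale}

Given a length $t$, the following lemma spends $O(t)$ edges per unit of genus, and removes nearly as much genus as any subgraph with much fewer than $t\gamma(M)$ edges.

\begin{lemma}\label{L:scale}
Given an embedded graph $M$ and an integer $t\ge100$, one can compute in polynomial time a set $A$ of edges such that, for every set $K$ of edges,
\[
\gamma(M/A)\le\gamma(M/K)+64|K|/t .
\]
The set $A$ is built in at most $4\gamma(M)$ steps, each of which adds a connected subgraph of the current graph $M/A$ with at most $t$ edges.
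\end{lemma}

Note that each step increases by at most one the number of components of $A$ as a subgraph of $M$. Indeed, the added edges either form a connected subgraph of $M$, or each of their components touches the previous ones.

\begin{proof}
Start with $A_0=\emptyset$. While $M/A_0$ has a non-null cycle with at most $t$ edges, add such a cycle to $A_0$. It suffices to test the fundamental cycles of a breadth-first search tree from each vertex. By Lemma~\ref{L:homology}(a), each step decreases the genus. From now on we work in $M_1=M/A_0$, in which every closed walk with at most $t$ edges is null.

\emph{Local search.} Let $C$ consist of a cut graph of minimum degree at least two in each component of $M_1$ of positive genus. What we use is that $C$ is connected in each of these components, and that its cycle space maps isomorphically onto the homology. An even subgraph that is vertex-disjoint from $C$ is orthogonal to every homology class, so it is null.

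An \emph{ear} is a path $P$ with distinct ends on $C$, and with no other vertex and no edge in $C$. There is a unique set $E_P$ of edges of $C$ such that $P\cup E_P$ is a null even subgraph. The ends of $P$ subdivide the branches of $C$ into \emph{segments}, and $E_P$ is a union of segments. If one of the segments of $E_P$ is longer than $P$, we replace it by $P$ and prune the vertices of degree one. This preserves the properties of $C$ and decreases $|C|$.

Two ears with the same first and last edges differ by an even subgraph disjoint from $C$, so they have the same set $E_P$. An improving ear can therefore be found by shortest path computations. In polynomial time, we reach a subgraph $C$ such that
\begin{equation}\label{E:local}
\text{for every ear $P$, every segment of $E_P$ has at most $|P|$ edges.}
\end{equation}
Call a branch \emph{short} if it has at most $t$ edges and \emph{long} otherwise. Let $A_1$ be the union of the short branches, and return $A=A_0\cup A_1$. We have added at most $\gamma(M)$ cycles and $3\gamma(M)$ branches.

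\emph{The long branches are far apart.} Let $\tau=\lfloor t/2\rfloor$. On each long branch choose a vertex, its \emph{midpoint}, at distance at least $\tau$ along the branch from both ends. We claim that distinct midpoints are at distance at least $\tau$ in $M_1$.

Fix a midpoint $z$, and let $\varphi(x)=\min(\tau,\dist_C(x,z))$ for $x\in V(C)$. Let $P$ be an ear with ends $x,x'$ such that $\varphi(x)<\varphi(x')$. The vertex $x$ has odd degree in $E_P$, so some segment of $E_P$ starts at $x$. It ends at $x'$ or at a node, and $\varphi$ equals $\tau$ at the nodes. In both cases~\eqref{E:local} gives $\varphi(x')\le\varphi(x)+|P|$. A path from $z$ to another midpoint consists of ears and of edges of $C$, and $\varphi$ goes from $0$ to $\tau$ along it. This proves the claim.

\emph{Comparison with $K$.} Let $K_1=K\setminus A_0$, viewed in $M_1$. Then $\gamma(M_1/K_1)\le\gamma(M/K)$. At most $2|K|/t$ of the closed walks of Lemma~\ref{L:homology}(b) are non-null, so Lemma~\ref{L:homology}(a) gives
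\[
\codim L(K_1)\le\gamma(M/K)+2|K|/t .
\]
By averaging, there is an integer $r\in[0,t/50]$ such that at most $50|K|/t$ edges of $K_1$ join vertices at distances $r$ and $r+1$ from $C$. Similarly, there is an integer $\rho\in[t/10,t/5]$ such that at most $12|K|/t$ edges of $K_1$ join vertices at distances $\rho$ and $\rho+1$ from the set of midpoints. Let $K_2$ be obtained from $K_1$ by deleting these two sets of edges. We show that $L(K_2)\subseteq L(A_1)$. This implies the lemma, since then
\[
\gamma(M/A)=\gamma(M_1/A_1)\le\codim L(A_1)\le\codim L(K_2)\le\gamma(M/K)+64|K|/t .
\]

A cycle $O$ of $K_2$ is of at least one of three kinds.

First, all its vertices may be at distance more than $r$ from $C$. Then $O$ is null.

Second, all its vertices may be within distance $\rho$ of a midpoint. As $2\rho+1<\tau$, this midpoint is the same for all of them. Then $O$ is a sum of closed walks with at most $2\rho+1\le t$ edges, so it is null.

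Third, all its vertices may be within distance $r$ of $C$, and at distance more than $\rho$ from every midpoint. Fix a shortest path forest rooted at $V(C)$, and extend each edge of $O$ at both ends by the forest paths to $C$. We get walks with at most $2r+1$ edges whose sum modulo two is $O$. Each of them is a closed walk, which is null, or an edge of $C$ not incident to a midpoint, or an ear $P$. In the last case, the ends of $P$ are at distance more than $\rho-r\ge2r+1$ from the midpoints. So a segment containing a midpoint is longer than $P$, and by~\eqref{E:local} the set $E_P$ avoids the midpoints. Dropping the closed walks and replacing each ear $P$ by $E_P$, we obtain an even subgraph of $C$ that is homologous to $O$ and avoids the midpoints. It is a union of short branches.
\end{proof}

\subsection{Making a neighborhood free}

Repeating Lemma~\ref{L:scale} at increasing scales could cost $\Theta(\opt(M))$ at each scale. To avoid this, we also cut along a neighborhood of $A$. For an integer $t\ge1$, let $N_t(A)$ be the set of edges with both ends within distance $t$ of $V(A)$. This set may be very large, but only a few paths in it are ever needed.

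\begin{lemma}\label{L:lift}
Let $A$ be a subgraph of $M$ with at most $a$ components, and let $Z=N_t(A)$. Given a planarizing subgraph $K'$ of $M/Z$, one can compute in polynomial time a planarizing subgraph of $M$ with at most $|K'|+|A|+(2t+1)(\gamma(M)+a)$ edges.
\end{lemma}

\begin{proof}
Let $g=\gamma(M)$, and let $F\subseteq Z$ be a shortest path forest rooted at $V(A)$ and reaching all the vertices within distance $t$. The subgraph $K'\cup Z$ of $M$ is planarizing. Take a spanning forest of it that contains $F$ and a spanning forest of $A$. Choose at most $g$ fundamental cycles whose classes span $L(K'\cup Z)$, and let $K$ be their union. By Lemma~\ref{L:homology}(a), $K$ is planarizing.

Consider the abstract graph obtained from $K\cup A\cup F$ by collapsing each component of $A\cup F$ to a vertex. Its cycle space has dimension at most $g$, and all its vertices have degree at least two, except possibly the at most $a$ collapsed ones. Hence at most $2(g+a)$ edge ends are incident to collapsed vertices. In particular, $K$ has at most $g+a$ edges in $Z\setminus(A\cup F)$. Every edge of $K\cap F$ lies on a cycle of $K$, so it lies on the forest path from one of these edge ends to $V(A)$. This gives $|K\cap F|\le2t(g+a)$.
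\end{proof}

In exchange, the optimum decreases.

\begin{lemma}\label{L:progress}
Let $g=\gamma(M)$, and let $\mu>0$ be such that $\gamma(M/K)+|K|/t\ge\mu$ for every set $K$ of edges. If $\gamma(M/A)\le\mu/8$, then
\[
\opt(M/N_t(A))\le\opt(M)-\frac{t\mu^2}{96g}.
\]
\end{lemma}

\begin{proof}
Taking $K=\emptyset$ shows that $\mu\le g$. Let $Z=N_t(A)$, and let $K^*$ be an optimal planarizing subgraph of $M$. By Lemma~\ref{L:homology}(d), it has at most $3g$ branches. The set $K^*\setminus Z$ is planarizing in $M/Z$, so we are done if $|K^*\cap Z|\ge t\mu/12$.

Otherwise there is $r\in\{0,\dots,t-1\}$ such that at most $\mu/12$ edges of $K^*$ join vertices at distances $r$ and $r+1$ from $V(A)$. The other edges of $K^*$ form two vertex-disjoint subgraphs: a subgraph $N$ within distance $r$, which has at most $t\mu/12$ edges, and a subgraph $F$ beyond distance $r$. Since $F$ does not touch $A$, it is also a subgraph of $M/A$.

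Let $s=t\mu/(12g)$. While some branch of $K^*$ with at least $s$ edges lies in an even subgraph of the remaining part of $F$ that is null \emph{in $M/A$}, delete this branch. Let $q$ be the number of deleted branches. These deletions do not change the homology classes spanned by $K^*\setminus A$ in $M/A$. So what remains is still planarizing in $M/A$, and
\[
\opt(M/Z)\le\opt(M/A)\le|K^*|-qs .
\]
It suffices to prove that $q\ge\mu/8$.

Let $F_1$ be the union of the even subgraphs of the remaining part of $F$ that are null in $M/A$. It consists of branches with fewer than $s$ edges, so $|F_1|\le3gs=t\mu/4$. Each deletion has lowered the dimension of the cycle space of $F$ by one, and the null even subgraphs form a subspace of codimension at most $\gamma(M/A)$. Hence $\rk F_1\ge\rk F-q-\mu/8$.

For $K=N\cup F_1$, we thus have $|K|\le t\mu/3$ and $\rk K^*-\rk K\le\mu/12+q+\mu/8$. The hypothesis and Lemma~\ref{L:homology}(c) give
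\[
\mu\le\gamma(M/K)+\frac{|K|}{t}\le2\Bigl(\frac{\mu}{12}+q+\frac\mu8\Bigr)+\frac\mu3=\frac{3\mu}4+2q ,
\]
as required.
\end{proof}

\subsection{Combining the scales}

\begin{proof}[Proof of Theorem~\ref{T:surface}]
We describe a recursive algorithm for unit lengths. If $\gamma(M)=0$, it returns the empty set. Otherwise it performs the following \emph{round}, in which $Q=520$, $g_i=\gamma(M)/Q^i$ and $M_0=M$.

\begin{enumerate}
\item For $i=1,2,\dots$, let $t_i$ be the least integer $t\ge100$ for which Lemma~\ref{L:scale}, applied to $M_{i-1}$, returns a set $A_i$ with $\gamma(M_{i-1}/A_i)\le g_i$. Put $M_i=M_{i-1}/A_i$. Stop at the first index $j\ge1$ such that $t_{j+1}\le2Qt_j$.
\item In $M_{j-1}$, let $A=A_j\cup A_{j+1}$ and $Z=N_{t_j}(A)$. Recursively compute a planarizing subgraph of $M_{j-1}/Z$.
\item Turn it into a planarizing subgraph of $M_{j-1}$ with Lemma~\ref{L:lift}, and add $A_1,\dots,A_{j-1}$.
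\end{enumerate}

If $t>64|E(M)|$, then Lemma~\ref{L:scale} returns a planarizing subgraph, as one sees by taking all the edges for $K$. So the numbers $t_i$ exist and are polynomially bounded, and therefore $j$ exists. Each round divides the genus by at least $Q$. The algorithm thus returns a planarizing subgraph in polynomial time.

Define the \emph{cost} of a round as the size of its output minus the size of the output of its recursive call. We have $|A_i|\le4t_ig_{i-1}$. By the choice of $j$, the numbers $t_ig_{i-1}$ at least double at each step up to $i=j$, and $t_{j+1}g_j\le2t_jg_{j-1}$. The subgraph $A$ has at most $8g_{j-1}$ components. By Lemma~\ref{L:lift}, the cost of the round is therefore $O(t_jg_{j-1})$.

If $t_j=100$, this cost is $O(\gamma(M))$. As the genus decreases geometrically, such rounds have a total cost linear in the initial genus, which is at most twice the initial optimum by Lemma~\ref{L:homology}(c).

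If $t_j>100$, then the attempt with $t=t_j-1$ has failed. By Lemma~\ref{L:scale}, every set $K$ of edges of $M_{j-1}$ satisfies $\gamma(M_{j-1}/K)+64|K|/(t_j-1)>g_j$, and hence
\[
\gamma(M_{j-1}/K)+|K|/t_j\ \ge\ \mu,\qquad\text{where }\mu=g_j/65 .
\]
Moreover, $\gamma(M_{j-1}/A)\le g_{j+1}=\mu/8$. Lemma~\ref{L:progress} and the inequality $\opt(M_{j-1})\le\opt(M)$ give
\[
\opt(M)-\opt(M_{j-1}/Z)\ \ge\ \frac{t_j\mu^2}{96g_{j-1}}\ =\ \Omega(t_jg_{j-1}).
\]
So the cost of such a round is at most a constant times the decrease of the optimum, and these decreases telescope. This proves the theorem for unit lengths, with some absolute integer ratio $c_0$.

Finally, suppose that the $m$ edges have arbitrary nonnegative lengths, and let $\ell^*$ be the minimum length of a planarizing subgraph. If the edges of length zero are planarizing, we return them. Otherwise we try every positive edge length $\lambda$ as the largest length in an optimal solution. We replace an edge of length $\ell$ by a path with
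\[
\min\bigl(\lfloor m\ell/\lambda\rfloor+1,\ c_0m(m+1)+1\bigr)
\]
unit edges, run the algorithm, and prune the vertices of degree one, so that the output consists of whole paths. For the right $\lambda$, the optimum of the subdivided graph is at most $m(m+1)$, so the output contains no path whose length was truncated. This optimum is also at most $m\ell^*/\lambda+m\le2m\ell^*/\lambda$. Hence the original length of the output is at most $2c_0\ell^*$.
\end{proof}

\paragraph{Open problems.} Theorem~\ref{T:main} does not cover vertex weights, nor edge deletion with a ratio independent of the degree. One obstacle is Lemma~\ref{L:radial}, where a badly chosen embedding is repaired by deleting a few vertices for each unit of genus, and these vertices could be expensive. It would also be interesting to reach a small explicit ratio, and to know whether vertex deletion to every proper minor-closed class can be approximated within a constant factor.

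\end{document}
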